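\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}

\title{Finite time blow-up of the total variation for small classical solutions of conservation laws in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct classical solutions of the compressible Euler equations in $\R^d$, $d\geq 2$, that start arbitrarily close to a constant state in $C^{1,\alpha}$ and whose total variation on a ball becomes infinite in finite time. They remain continuous and close to the constant up to and including that time. The result holds for every system with a strictly convex entropy whose fastest characteristic speed is simple, genuinely nonlinear and has nonzero curvature.
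\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\geq2$, let $\mathcal O\subset\R^n$ be open and convex, and let $f_1,\dots,f_d:\mathcal O\to\R^n$ be smooth. A $C^1$ function $u(t,x)$ with values in $\mathcal O$ is a classical solution of the system of conservation laws with fluxes $f_j$ if
\begin{equation}\label{CL}
\partial_tu+\sum_{j=1}^d\partial_jf_j(u)=0
\end{equation}
holds at every point. We write $A_j=Df_j$ and $A(u,\xi)=\sum_j\xi_jA_j(u)$, fix a state $\bar u\in\mathcal O$, and make three assumptions.
\begin{itemize}
\item[(H1)] There are smooth functions $\eta,\eta_1,\dots,\eta_d$ on $\mathcal O$ with $D\eta_j=D\eta\,A_j$ and $S:=D^2\eta>0$. In particular the matrices $SA_j$ are symmetric.
\item[(H2)] The largest eigenvalue $\tau(u,\xi)$ of $A(u,\xi)$ is simple at $(\bar u,e_1)$, and there $D_u\tau\cdot r\neq0$, where $r$ is a corresponding eigenvector.
\item[(H3)] $\partial_{\xi_2}^2\tau(\bar u,e_1)\neq0$.
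\end{itemize}
The main example is the compressible Euler system for a polytropic gas, isentropic or not. There $\tau=\mathbf v\cdot\xi+c|\xi|$, with $\mathbf v$ the velocity and $c$ the speed of sound. The three assumptions hold at every state with positive density and pressure.

In one space dimension the theory of (\ref{CL}) is built on the total variation. Glimm \cite{Glimm} proved that data with small total variation have a global entropy solution whose total variation stays small. For large data this can fail for suitably designed systems, as shown by Jenssen \cite{Jenssen}; see also \cite{BCZ} for approximate solutions of the $p$-system. For a scalar equation the total variation does not increase, in any dimension, by the work of Kru\v{z}kov \cite{Kruzkov}.

For systems in several dimensions, Rauch \cite{Rauch} proved that an estimate $\|\nabla u(t)\|_{L^1}\leq C\|\nabla u(0)\|_{L^1}$ for small smooth perturbations of $\bar u$ forces the matrices $A_j(\bar u)$ to commute. This excludes such an estimate for the Euler equations. His proof linearizes at $\bar u$ and applies a theorem of Brenner \cite{Brenner}. It does not give a solution that leaves $BV$. It also cannot say whether more regular data keep a bounded variation, since the linearized system preserves $H^1_{loc}\subset BV_{loc}$. Solutions that do leave $BV$ were found by De Lellis \cite{DeLellis}, after an example of Bressan \cite{Bressan}. They concern the Keyfitz--Kranzer system, which reduces to a scalar law and a transport equation, and they start from rough $BV$ data.

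Much is known about the way smooth solutions break down; see Sideris \cite{Sideris}, Alinhac \cite{Alinhac}, Christodoulou \cite{Christodoulou}, Buckmaster, Shkoller and Vicol \cite{BSV}, and Klainerman, Wang, Yang and Yu \cite{KWYY}. The results closest to our setting are those of Speck, Holzegel, Luk and Wong \cite{SHLW} and of Luk and Speck \cite{LS}. They show that shock formation in a plane simple wave is stable under perturbations that are small in a Sobolev space of high order. The perturbed solution stays regular in coordinates adapted to the characteristics, and its gradient is controlled by the inverse of the Jacobian of these coordinates. Its total variation therefore remains locally bounded up to the first singular time. At low regularity, Lindblad \cite{Lindblad}, An, Chen and Yin \cite{ACY} and Deng and Shao \cite{DS} proved ill-posedness in $H^2(\R^3)$ or $H^{7/4}(\R^2)$. These norms are much stronger than the total variation, and are already infinite for an ordinary shock.

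The question we address is whether the total variation of a small classical solution can blow up. We show that it can, for every system satisfying (H1)--(H3), and that it can do so before any discontinuity appears. We have not found in the literature an example of this kind, from data small in $C^1$, for the Euler equations in any dimension $d\geq2$.

\subsection{The main theorems}

Assume (H1)--(H3). There is $\alpha\in(0,1)$, depending only on the system and on $\bar u$, for which the following three statements hold.

\begin{theorem}[Norm inflation from $C^{1,\alpha}$ to $BV$]\label{inflation}
For every $\varepsilon>0$ there are $T>0$ and a ball $B\subset\R^d$ with the following property. For every $M>0$ there is a $C^\infty$ solution of (\ref{CL}) on $[0,T]\times\R^d$ such that
\begin{equation}\label{small}
\|u(0)-\bar u\|_{C^{1,\alpha}(\R^d)}+\|u-\bar u\|_{L^\infty([0,T]\times\R^d)}\leq\varepsilon
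\end{equation}
and $\TV(u(T);B)\geq M$.
\end{theorem}

\begin{theorem}[Blow-up of the total variation]\label{blowup}
For every $\varepsilon>0$ there are $T>0$, a ball $B$ and a continuous function $u$ on $[0,T]\times\R^d$ satisfying (\ref{small}), such that $u\in C([0,T);C^{1,\alpha}(\R^d))$ is a classical solution of (\ref{CL}) for $t<T$ and
$$\lim_{t\to T^-}\int_B|\nabla u(t,x)|\,dx=\infty,\qquad u(T)\notin BV(B).$$
The initial datum is equal to $\bar u$ outside a slab and is $C^\infty$ outside a hyperplane.
\end{theorem}

\begin{theorem}[Non existence in $BV$]\label{nonexistence}
Let $\mathcal K\subset\mathcal O$ be a compact convex neighbourhood of $\bar u$ and let $\varepsilon>0$. There are $T>0$ and a datum $u_0$, with $u_0-\bar u$ compactly supported and
$$\|u_0-\bar u\|_{C^{1,\alpha}(\R^d)}+\|u_0-\bar u\|_{W^{1,1}(\R^d)}\leq\varepsilon,$$
such that no entropy solution with datum $u_0$ and values in $\mathcal K$ belongs to $L^\infty(0,T;BV_{loc}(\R^d))$.
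\end{theorem}

\begin{remark}
The phenomenon is nonlinear and multidimensional. Scalar laws can satisfy (H1) and (H2), and they preserve $BV$. Linear acoustics satisfies everything except $D_u\tau\cdot r\neq0$, and it preserves $H^1_{loc}$. For the Euler equations the proof shows that the density itself has infinite variation at time $T$; see Remark \ref{density}.
\end{remark}

\begin{remark}
Our exponent $\alpha$ is small, and we have not tried to compute it. We do not know whether the total variation can blow up at the first singular time for small $C^\infty$ data. By \cite{LS}, for the three-dimensional Euler equations this does not happen for very regular perturbations of the plane waves considered there.
\end{remark}

\subsection{The strategy of the proof}

We perturb a plane compression wave $b$ whose characteristics would meet at time $1+\mu$, and we observe it at time $1$. Put $m=1+\mu-t$. A short wave that travels inside the compression has its amplitude and its normal frequency both multiplied by $1/m$. If its slope is of order $\mu$ at $t=0$, then at $t=1$ it is of order $1/\mu$ in a slab of width comparable to $\mu$. Such a wave contributes an amount of order one to the total variation. It cannot contribute more, because a steeper wave would break before $t=1$. On the line this is the end of the story.

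In several dimensions we can use $K$ short waves in different directions. We work with the pseudo-solution, that is, the solution up to a small source term,
$$\tilde u=b+\lambda\sum_{k=1}^K\nu_k\,z_k\Big(t,x,\frac{\psi_k(t,x)}{\lambda\nu_k}\Big)R_k(t,x)+\text{correctors},\qquad \nu_k=\mu^{k/K}.$$
Here the $\psi_k$ are characteristic phases of $b$ and the $R_k$ are eigenvectors. By (H3), and because the wavelengths $\lambda\nu_k$ are separated, there are no resonances between different waves among the harmonics that matter. Each profile $z_k$ then solves its own Burgers equation, and the breaking time does not depend on $K$. The slopes add like independent random variables. The total variation at $t=1$ is thus of order $\sqrt K$, while the initial slope is at most of order $K\mu$.

To make the perturbation small in $C^{1,\alpha}$ we must take $\lambda$ to be a power of $\mu$ that does not depend on $K$. The main point of the estimates is that $K$ affects the constants but never the exponents. This gives Theorem \ref{inflation}.

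For Theorem \ref{blowup} we place infinitely many such groups of waves on a single compression wave, each one ahead of the previous ones. Since $\tau$ is the fastest speed, a group never affects the region in front of it. The next group therefore starts on an exact plane wave.

Several of the tools are classical. The expansion is that of weakly nonlinear geometric optics, due to Choquet-Bruhat \cite{CB} for one phase and developed for several phases in \cite{HMR,JMR}. The passage from an approximation of high order to an exact solution follows Gu\`es \cite{Gues}. These works keep the background fixed, whereas ours degenerates with the wavelength. The lower bound is the usual moment argument for lacunary series \cite{Zygmund}. Amplification of a short wave packet by compression is also used in \cite{DS}, to inflate the $H^2$ norm. Adding countably many inflating pieces to reach an infinite norm is the scheme used for incompressible flows by Bourgain and Li \cite{BL} and by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; the word pseudo-solution is from \cite{CMZ}.

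Section 2 contains the construction of one group of waves and the proof of Theorem \ref{inflation}. Theorems \ref{blowup} and \ref{nonexistence} are proved in Section 3.

\subsection{Notation}

We write $x=(x_1,x')$ and $\T=\R/2\pi\mathbb Z$. The symbol $\nabla$ denotes the gradient in $x$, and $[\,\cdot\,]_\alpha$ is the H\"older seminorm. For an open set $Q$, $\TV(u;Q)$ is the total variation of $u$ on $Q$. It equals $\int_Q|\nabla u|$ for $C^1$ functions, and it is lower semicontinuous under convergence in $L^1(Q)$. A smooth solution on $[0,1]\times\R^d$ is always understood to have bounded derivatives of all orders.

A constant is called \emph{absolute} if it depends only on the system, on $\bar u$, and on the objects $\cB$, $\sigma_0$, $W_1$ fixed in Section \ref{plane}. Absolute constants are denoted by $C_*$. Constants denoted by $C$ may depend on all the parameters except $\mu$ and $\lambda$.

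\subsection{Entropy solutions}\label{entropy}

An entropy solution with datum $u_0$ is a measurable function with values in a compact subset of $\mathcal O$ that satisfies (\ref{CL}) in the sense of distributions, with $u(0)=u_0$, and such that
$$\iint\Big(\eta(u)\partial_t\varphi+\sum_j\eta_j(u)\partial_j\varphi\Big)dx\,dt+\int\eta(u_0)\varphi(0,x)\,dx\geq0$$
for all $0\leq\varphi\in C_c^\infty([0,T)\times\R^d)$.

We use the weak-strong uniqueness theorem of Dafermos and DiPerna \cite{DiPerna}, \cite[Chapter V]{Dafermos}. For each compact convex $\mathcal K\subset\mathcal O$ there is a speed $c_{\mathcal K}$ with the following property. Suppose that a Lipschitz solution and an entropy solution on $[0,t_0]\times\R^d$ take values in $\mathcal K$, and that their data agree for $|x|<L+c_{\mathcal K}t_0$. Then they agree almost everywhere in $[0,t_0]\times\{|x|<L\}$.

\section{Norm inflation in $BV$}

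\subsection{Compression waves}\label{plane}

After replacing $x_1$ by $x_1-\tau(\bar u,e_1)t$ we may assume that $\tau(\bar u,e_1)=0$. Fix a closed ball $\cB\subset\mathcal O$ centred at $\bar u$ and a number $\sigma_0>0$ such that (H2) and (H3) remain true at $(u,e_1+\sigma e_2)$ for all $u\in\cB$ and $|\sigma|\leq\sigma_0$. On the positive multiples of these directions choose smooth right and left eigenvectors $r(u,\xi)$ and $\ell(u,\xi)$, homogeneous of degree zero in $\xi$, with $\ell r=1$ and $D_u\tau\cdot r=\xi_1$. Differentiating $Ar=\tau r$ gives
\begin{equation}\label{ident}
\ell A_jr=\partial_{\xi_j}\tau,\qquad \sum_j\xi_j\,\ell\,D^2f_j(r,r)=\xi_1 .
\end{equation}
Let $\Gamma$ solve $\Gamma'=r(\Gamma,e_1)$, $\Gamma(0)=\bar u$, and put
$$H(w,\sigma)=\tau(\Gamma(w),e_1+\sigma e_2).$$
Then $H(w,0)=w$ and $\partial_\sigma^2H\neq0$. If $w(t,x_1)$ solves Burgers' equation, then $\Gamma(w)$ solves (\ref{CL}).

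Fix $W_1\in C_c^\infty(\R)$ with $W_1(y)=-y$ on $[-1,0]$ and $W_1'>-1$ elsewhere. We only consider $a\in(0,1)$ so small that $\Gamma(w)$ lies in the middle half of $\cB$ for $|w|\leq a\|W_1\|_\infty$, and that $a$ is less than a quarter of the radius of $\cB$. Let $\zeta:\R\to[0,1]$ be smooth and nonincreasing, with $\zeta'$ supported in $[-a,0]$. Define the plane wave $v_\zeta$ by
$$W(y)=\frac{aW_1(y/a)}{1+\zeta(y)},\qquad v_\zeta(t,x)=\Gamma(W(y))\quad\text{where}\quad x_1=y+tW(y).$$
We call $y$ the label of the point $(t,x)$. Since $W_1\geq0$ on $[-1,0]$,
\begin{equation}\label{slope}
W'(y)\geq\frac{W_1'(y/a)}{1+\zeta(y)}\geq-\frac1{1+\zeta(y)} .
\end{equation}
Hence $v_\zeta$ is a smooth solution for $t<1$.

For $\mu\in(0,1]$ and $0<h\leq a/8$ we use from now on the notation
$$m=1+\mu-t,\qquad w=-\frac{x_1}{m},\qquad I=[2h,3h],\qquad\Omega=\{(t,x)\in[0,1]\times\R^d:\ w\in I\}.$$
Note that $\mu\leq m\leq2$ for $t\in[0,1]$.

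\begin{definition}\label{background}
A \emph{background} is a family $b=b^\mu$, defined for all small $\mu>0$, of smooth solutions of (\ref{CL}) on $[0,1]\times\R^d$ with values in a fixed compact subset of the interior of $\cB$, such that $b=\Gamma(w)$ in $\Omega$ and
\begin{equation}\label{bbounds}
|\nabla b|\leq\frac{C_*}{m}+C,\qquad|\partial_{t,x}^\beta b|\leq C_\beta\,\mu^{-2|\beta|}\quad\text{for all }\beta .
\end{equation}
\end{definition}

\begin{lemma}\label{planelemma}
Let $\zeta^\mu$ be a family of functions as above, bounded in every $C^k$. Assume that $\zeta^\mu\geq\mu$ everywhere and $\zeta^\mu=\mu$ on $[-6h,\infty)$. Then $v_{\zeta^\mu}$ is a background, and the labels of the points of $\Omega$ lie in $[-6h,-2h]$.
\end{lemma}

\begin{proof}
By (\ref{slope}), $1+tW'\geq m/(1+\mu)\geq\mu/2$. The quotient $|W'|/(1+tW')$ is at most $1/m$ where $W'<0$ and at most $C$ where $W'\geq0$. This is the first bound in (\ref{bbounds}). The second follows from the chain rule, because $\partial_1=(1+tW')^{-1}\partial_y$ and $\partial_t|_x=\partial_t|_y-W\partial_1$.

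For $y\in[-6h,0]$ we have $W=-y/(1+\mu)$, hence $x_1=-mW$. So $W=w$ there, and $w\in I$ corresponds to $y\in-(1+\mu)I\subset[-6h,-2h]$.
\end{proof}

For the rest of this section we fix a background $b$, and we denote the linearized operator by
$$\cL U=\partial_tU+\sum_j\partial_j(A_j(b)U).$$

\subsection{Estimates on the phases}

In $\Omega$ we use the coordinates $(t,w,x')$. In these coordinates
\begin{equation}\label{coords}
\partial_1=-\frac1m\partial_w,\qquad\partial_t|_x=\partial_t|_w+\frac wm\partial_w .
\end{equation}
We call a function \emph{regular} if it and all its derivatives in $(t,w,x')$ are bounded, uniformly in $\mu$ and in the parameter $s$ introduced below. A Cartesian derivative of order $j$ of a regular function is $O(m^{-j})$.

\begin{lemma}\label{phases}
There is $s_0\in(0,\sigma_0/8)$, depending only on $h$, such that for $|s|\leq s_0$ there are regular functions $\phi(t,w)$ and $G(t,w)$ with the following properties in $\Omega$.
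\begin{itemize}
\item[(a)] The phase $\psi=\phi+sx_2$ solves $\partial_t\psi+\tau(b,\nabla\psi)=0$. With $p=-\partial_w\phi$ and $\sigma=sm/p$,
$$\nabla\psi=\frac pm(e_1+\sigma e_2),\qquad\frac12\leq p\leq2,\qquad\partial_s\sigma\geq\frac m2 .$$
\item[(b)] The vector field $D=\partial_t+\nabla_\xi\tau(b,\nabla\psi)\cdot\nabla$ has regular coefficients in the coordinates $(t,w,x')$, and they do not depend on $x'$. Moreover $Dw=O(s^2)$ and $|Dx'|\leq C_*$.
\item[(c)] $G$ is bounded below by a positive constant independent of $s$ and $\mu$. Let $r$ and $\ell$ be evaluated at $(b,\nabla\psi)$, and put $R=Gr/m$. Then for every scalar function $g$,
$$\ell\,\cL(gR)=\frac Gm\,Dg .$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $H=w+\sigma H_1(w,\sigma)$ with $H_1$ smooth. By (\ref{coords}) and the homogeneity of $\tau$, the eikonal equation reads $\partial_t\phi-wp/m+pH(w,\sigma)/m=0$. The singular terms cancel, and we are left with
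$$\partial_t\phi+sH_1\Big(w,\frac{sm}p\Big)=0 .$$
We impose $\phi(0,w)=-w$ on $[h,4h]$. This equation is smooth in all its arguments, including $\mu\in[0,1]$, and for $s=0$ its solution is $-w$. For small $s$ the method of characteristics therefore gives a solution on $[0,1]\times I$ that is smooth in $(t,w,s,\mu)$. It satisfies $p=1+O(s)$ and $\partial_s(s/p)=1+O(s)$. This proves (a). The transport equations below are solved in the same way, with data on an interval slightly larger than $I$.

Euler's identity gives $\partial_{\xi_1}\tau=H-\sigma\partial_\sigma H=w-\sigma^2\partial_\sigma H_1$. Hence
$$Dw=\frac{w-\partial_{\xi_1}\tau}{m}=\frac{s^2m}{p^2}\,\partial_\sigma H_1 ,$$
and (b) follows.

By (\ref{ident}), $\ell\cL(gr)=Dg+(\ell\cL r)g$. The vector $r$ is a regular function of $(t,w)$, and by (\ref{coords})
$$\ell\cL r=\ell\,\partial_t|_wr+\frac1m\ell(w-A_1)\partial_wr-\frac1m\ell\,D^2f_1(\Gamma',r).$$
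The row vector $\ell(w-A_1)$ and the scalar $\ell D^2f_1(\Gamma',r)-1$ are smooth functions of $(w,\sigma)$ that vanish at $\sigma=0$; for the second we use (\ref{ident}). Since $\sigma/m=s/p$ is regular, so is $\ell\cL r+1/m$. Define $G$ by
$$DG+\Big(\ell\cL r+\frac1m\Big)G=0,\qquad G|_{t=0}=1 .$$
Then $G$ is regular and bounded below. As $D(1/m)=1/m^2$, we obtain (c).
\end{proof}

Fix an integer $K\geq2$ and put
$$s_k=\frac{k}{K}s_0,\qquad\rho=\mu^{1/K},\qquad\nu_k=\rho^k,\qquad k=1,\dots,K .$$
A subscript $k$ on $\psi,p,\sigma,D,G,r,\ell,R$ means that $s=s_k$. Let
$$M_k=\partial_t\psi_k+A(b,\nabla\psi_k)=\frac{p_k}m\big(A_1+\sigma_kA_2-H(w,\sigma_k)\big),\qquad M_\gamma=\sum_k\frac{\gamma_k}{\nu_k}M_k\quad(\gamma\in\mathbb Z^K).$$
The kernel of $M_k$ is spanned by $r_k$, and its range is $\ker\ell_k$. The next lemma is the only place where (H3) is used.

\begin{lemma}\label{nonresonance}
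Let $\mu$ be small, depending on $K$ and $h$. If $\gamma$ has at least two nonzero entries and $|\gamma|_\infty\leq\rho^{-1/2}$, then $M_\gamma$ is invertible in $\Omega$ and $|M_\gamma^{-1}|\leq C/\mu$.
\end{lemma}

\begin{proof}
We omit $w$ from the notation. Let $k>k'$ be the two largest indices of nonzero entries of $\gamma$, and put $\omega_i=\gamma_ip_i/\nu_i$. Then $|\omega_{k'}|\geq1/2$ and
$$|\omega_i|\leq4\rho^{1/2}|\omega_k|\quad(i<k),\qquad|\omega_i|\leq4\rho^{1/2}|\omega_{k'}|\quad(i<k').$$
Let $\omega=\sum_i\omega_i$ and $\bar\sigma=\sum_i\omega_i\sigma_i/\omega$. For small $\mu$ we have $|\omega|\geq|\omega_k|/2$ and $|\bar\sigma-\sigma_k|\leq Cm|\omega_{k'}/\omega_k|$. In particular $|\bar\sigma|\leq\sigma_0$. Now
$$mM_\gamma=\omega\big(A_1+\bar\sigma A_2-H(\bar\sigma)\big)-\Delta,\qquad\Delta=\sum_i\omega_iH(\sigma_i)-\omega H(\bar\sigma).$$

The scalar $\Delta$ does not change if we subtract an affine function from $H$. We subtract the tangent at $\sigma_k$ and call the result $\tilde H$. By (H3), $|\tilde H(\sigma)|$ is comparable to $(\sigma-\sigma_k)^2$. The terms with $i<k'$, and the term $\omega\tilde H(\bar\sigma)$, are at most $C\rho^{1/2}m^2|\omega_{k'}|$. Therefore
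$$\Delta=\omega_{k'}\big(\tilde H(\sigma_{k'})+O(\rho^{1/2}m^2)\big).$$
By Lemma \ref{phases}(a), $|\sigma_{k'}-\sigma_k|\geq ms_0/(2K)$. So for small $\mu$,
$$C^{-1}m^2|\omega_{k'}|\leq|\Delta|\leq Cm^2|\omega_{k'}|.$$

The matrix $mM_\gamma$ is symmetric for the scalar product given by $S(b)$. One of its eigenvalues is $-\Delta$. Since $\tau$ is simple, the others have modulus at least $|\omega|/C_*-|\Delta|\geq|\omega_k|/C$. Hence $|M_\gamma^{-1}|\leq C/m$.
\end{proof}

\subsection{The pseudo-solution}

Let $I'$ be the middle third of $I$. Choose a smooth function $\chi(w,x')$ with $0\leq\chi\leq1$, with compact support in $\{w\in\operatorname{int}I,\ |x'|<C_*\}$, and equal to one on a neighbourhood of $I'\times[-C_*',C_*']^{d-1}$. Here $C_*'$ exceeds by one the bound for $|Dx'|$ in Lemma \ref{phases}. Let $\chi_k$ solve $D_k\chi_k=0$ with $\chi_k|_{t=0}=\chi$, and let $\mathcal T_k=\supp\chi_k$.

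We decrease $s_0$, independently of $K$, so that the tubes $\mathcal T_k$ stay in a compact subset of $\{w\in\operatorname{int}I\}$ and
\begin{equation}\label{core}
\chi_k=1\quad\text{for}\quad t\in[0,1],\ w\in I',\ x'\in[0,1]^{d-1}.
\end{equation}

\paragraph{The leading profiles.}
Put $\Theta_k=p_kG_k/m^2$, and let $\Lambda_k(t,w)$ solve $D_k\Lambda_k=\Theta_k$ with $\Lambda_k|_{t=0}=0$. There is $c_0>0$, independent of $K$ and $\mu$, such that $0\leq c_0\Lambda_k\leq1/(2m)$. The derivatives of $\Lambda_k$ of order $j$ in $(t,w)$ are $O(m^{-1-j})$.

For $0\leq\kappa\leq1/2$ let $Z(\kappa,\theta)$ be the solution of $Z=\sin(\theta-\kappa Z)$. It is smooth on $[0,\frac12]\times\T$ and odd in $\theta$. Substituting $\theta=\vartheta+\kappa\sin\vartheta$ we find
\begin{equation}\label{Z}
|\partial_\theta Z|\leq2,\qquad\frac1{2\pi}\int_\T|\partial_\theta Z|^2d\theta=\frac1{2\pi}\int_\T\frac{\cos^2\vartheta}{1+\kappa\cos\vartheta}\,d\vartheta\geq\frac13 .
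\end{equation}
Define
$$z_k(t,x,\theta_k)=c_0\mu\chi_k\,Z(c_0\mu\chi_k\Lambda_k,\theta_k).$$
Then $z_k=c_0\mu\chi_k\sin(\theta_k-\Lambda_kz_k)$. Differentiating this relation gives the Burgers equation in
\begin{equation}\label{burgers}
D_kz_k+\Theta_kz_k\partial_{\theta_k}z_k=0,\qquad\int_\T z_k\,d\theta_k=0,\qquad|\partial_{\theta_k}^jz_k|\leq C_j\mu ,
\end{equation}
and the other two properties are clear from the definition.

\paragraph{Tame profiles.}
A family of smooth functions $U(t,x,\theta)$ on $[0,1]\times\R^d\times\T^K$, indexed by $\mu$, is called \emph{tame} with exponents $P_0\leq P_1\leq\dots$ if
\begin{itemize}
\item it vanishes for $|x|\geq C$;
\item for each $k$, it does not depend on $\theta_k$ when $(t,x)\notin\mathcal T_k$;
\item $|\partial_{t,x}^\beta\partial_\theta^{\beta'}U|\leq C_{\beta,\beta'}\,\mu^{-P_{|\beta|}}$ for all $\beta$ and $\beta'$.
\end{itemize}
It is essential that the exponent does not depend on $\beta'$. We call $U$ \emph{negligible} if it is tame with every choice of exponents, including negative ones.

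The functions $z_k$ and $\nu_kz_kR_k$ are tame with absolute exponents. Tameness is preserved by sums, products, derivatives, multiplication by smooth functions of $b$, and the operators
$$\mathcal D_j=\sum_k\frac{\partial_j\psi_k}{\nu_k}\partial_{\theta_k},\qquad\mathcal M=\sum_k\frac{M_k}{\nu_k}\partial_{\theta_k}.$$
Here we use $\nu_k\geq\mu$. For each of these operations, and for those of the next lemma, the new exponents are determined by the old ones and by absolute constants. They do not involve $K$, $h$, or the constants $C$ and $C_\beta$ in (\ref{bbounds}). We will apply them in a number of rounds that depends only on $d$. \emph{All the exponents that occur are therefore absolute.}

For a tame $F=\sum_\gamma F_\gamma e^{i\gamma\cdot\theta}$ we write $\langle F\rangle=F_0$. We denote by $F^{(k)}$ the sum of the modes whose only nonzero entry is $\gamma_k$. It vanishes outside $\mathcal T_k$.

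\begin{lemma}\label{linear}
Let $F$ be tame.
\begin{itemize}
\item[(a)] If $\langle F\rangle=0$ and $\ell_kF^{(k)}=0$ for all $k$, there is a tame $V$ with $\langle V\rangle=0$ such that $\mathcal MV+F$ is negligible.
\item[(b)] If $F$ does not depend on $\theta$, the solution of $\cL U=F$ with $U|_{t=0}=0$ is tame.
\item[(c)] If $F$ is scalar and $F=F^{(k)}$, the solution of $D_kg+\partial_{\theta_k}(\Theta_kz_kg)=F$ with $g|_{t=0}=0$ is tame, and $g=g^{(k)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On the mode $\gamma$, the operator $\mathcal M$ acts as $iM_\gamma$. For every $j$,
\begin{equation}\label{decay}
|\partial_{t,x}^\beta F_\gamma|\leq C_{\beta,j}\,\mu^{-P_{|\beta|}}|\gamma|^{-j}.
\end{equation}
We put $V_0=0$ and distinguish three kinds of nonzero modes.

If only $\gamma_k$ is nonzero, then $F_\gamma\in\ker\ell_k$. We put $V_\gamma=i\nu_k\gamma_k^{-1}M_k^{-1}F_\gamma$. Here $M_k^{-1}$ is the inverse of $M_k$ on $\ker\ell_k$, extended by zero on $r_k$, which is $m$ times a regular matrix.

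If $\gamma$ is as in Lemma \ref{nonresonance}, we put $V_\gamma=iM_\gamma^{-1}F_\gamma$. Since $|\partial_{t,x}^\beta M_\gamma|\leq C|\gamma|\mu^{-2-|\beta|}$, we have $|\partial_{t,x}^\beta M_\gamma^{-1}|\leq C|\gamma|^{|\beta|}\mu^{-1-4|\beta|}$. The powers of $|\gamma|$ are absorbed by (\ref{decay}).

For the remaining modes we put $V_\gamma=0$. They satisfy $|\gamma|_\infty>\mu^{-1/(2K)}$. Since $j$ is arbitrary in (\ref{decay}), their sum in $F$ is negligible.

The function $V$ is real. Each $V_\gamma$ vanishes wherever $F_\gamma$ does, so $V$ is tame.

(b) The solution has bounded support by finite speed of propagation. Let
$$E_j^2=\sum_{|\beta|=j}\int S(b)\partial_x^\beta U\cdot\partial_x^\beta U\,dx .$$
The standard energy estimate and (\ref{bbounds}) give
$$\frac{d}{dt}E_j\leq C_{*,j}\|\nabla b\|_{L^\infty}E_j+C\mu^{-P_j'}\Big(1+\sum_{i<j}E_i\Big),$$
where $C_{*,j}$ is absolute and $P_j'$ depends only on $j$ and $P_j$. Since $\int_0^1\|\nabla b\|_{L^\infty}dt\leq C_*\log(1/\mu)+C$, Gronwall's inequality costs an absolute power of $1/\mu$. Induction on $j$ and the Sobolev embedding bound the derivatives in $x$. The equation then bounds the derivatives in $t$.

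(c) Use as coordinates the time and the starting point of the integral curves of $D_k$. This change of variables from $(t,w,x')$ and its inverse have regular derivatives. In the new coordinates the equation is a family of linear transport equations on $\T$,
$$\partial_tg+\partial_{\theta_k}(\Theta_kz_kg)=F .$$
Thus $g$ vanishes outside $\mathcal T_k$ and has zero mean.

By (\ref{burgers}), all $\theta_k$-derivatives of $\Theta_kz_k$ are $O(\mu/m^2)$, and $\int_0^1\mu m^{-2}dt\leq1$. The solution operator is therefore bounded on each $H^j(\T)$, uniformly in $\mu$. This gives the bounds for $\beta=0$, with an exponent independent of $j$.

A derivative of $g$ with respect to the starting point solves the same equation. Its source contains derivatives of $F$, and derivatives of $g$ of lower order in the starting point, with one more derivative in $\theta_k$ and tame coefficients. Extra derivatives in $\theta_k$ do not change the exponents, so we conclude by induction. The derivatives in $t$ are again given by the equation.
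\end{proof}

\paragraph{The correctors.}
Put $N=d+6$ and $J=d+3$. We look for
\begin{equation}\label{ansatz}
\tilde u=b+\sum_{q=1}^{N+1}\lambda^qU_q\Big(t,x,\frac{\psi_1}{\lambda\nu_1},\dots,\frac{\psi_K}{\lambda\nu_K}\Big),\qquad U_1=\sum_{k}\nu_kz_kR_k ,
\end{equation}
with tame $U_q$. This is a smooth function on $[0,1]\times\R^d$, because $U_q$ depends on $\theta_k$ only inside $\mathcal T_k$. Its source term is
$$\mathcal F=\partial_t\tilde u+\sum_j\partial_jf_j(\tilde u).$$

\begin{lemma}\label{pseudo}
There are tame profiles $U_2,\dots,U_{N+1}$ and an absolute $P_*\geq1$ such that the following holds if $P\geq P_*$, $\lambda=\mu^{2P}$, and $\mu$ is small. The functions $\tilde u-b$ and $\mathcal F$ are supported in a bounded set independent of $\mu$. At $t=0$, $\tilde u-b$ is supported in $\supp\chi$. Moreover
\begin{align}
&|\tilde u-b|+\Big|\nabla(\tilde u-b)-\sum_k\partial_{\theta_k}z_k\;R_k\otimes\nabla\psi_k\Big|\leq C\mu,\label{grad}\\
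&|\partial_x^\beta\tilde u|+|\partial_x^\beta b|\leq C\mu^{-P}\lambda^{1-|\beta|}\qquad(1\leq|\beta|\leq J+1),\label{high}\\
&|\partial_x^\beta\mathcal F|\leq C\mu^{-P}\lambda^{N+1-|\beta|}\qquad(|\beta|\leq J).\label{source}
\end{align}
\end{lemma}

\begin{proof}
Taylor's formula in $\lambda$ gives
$$f_j\Big(b+\sum_q\lambda^qU_q\Big)=f_j(b)+A_j(b)\sum_q\lambda^qU_q+\sum_{q=2}^{N+1}\lambda^qQ_{j,q}+\lambda^{N+2}Q_j^{\rm rem}.$$
The term $Q_{j,q}$ is a polynomial in $U_1,\dots,U_{q-1}$ whose coefficients are smooth functions of $b$. We have $Q_{j,2}=\frac12D^2f_j(U_1,U_1)$. For $q\geq2$, the difference $Q_{j,q+1}-D^2f_j(U_1,U_q)$ depends only on $U_1,\dots,U_{q-1}$. We set $Q_{j,1}=0$.

After the substitution in (\ref{ansatz}), $\partial_j$ acts on a profile as $\partial_j+\lambda^{-1}\mathcal D_j$, and similarly for $\partial_t$. Hence
\begin{equation}\label{expansion}
\mathcal F=\mathcal MU_1+\sum_{q=1}^N\lambda^q(\mathcal MU_{q+1}+F_q)+\lambda^{N+1}F^{\rm rem},
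\end{equation}
where
\begin{align*}
F_q&=\cL U_q+\sum_j(\mathcal D_jQ_{j,q+1}+\partial_jQ_{j,q}),\\
F^{\rm rem}&=\cL U_{N+1}+\sum_j\big(\partial_jQ_{j,N+1}+\mathcal D_jQ_j^{\rm rem}+\lambda\partial_jQ_j^{\rm rem}\big).
\end{align*}
In these two formulas $\cL$ and $\partial_j$ act at fixed $\theta$. We have $\mathcal MU_1=0$. We now choose the profiles so that $\mathcal MU_{q+1}+F_q$ is negligible for $1\leq q\leq N$.

\emph{The case $q=1$.} Since $\langle U_1\rangle=0$, we have $\langle F_1\rangle=0$. A product $z_iz_k$ with $i\neq k$ contains only modes with two nonzero entries. So (\ref{ident}), Lemma \ref{phases}(c) and (\ref{burgers}) give
$$\ell_kF_1^{(k)}=\nu_k\frac{G_k}m\big(D_kz_k+\Theta_kz_k\partial_{\theta_k}z_k\big)=0 .$$
Lemma \ref{linear}(a) provides a tame $V_2$, with zero mean, such that $\mathcal MV_2+F_1$ is negligible.

\emph{The case $2\leq q\leq N$.} Suppose that $U_1,\dots,U_{q-1}$ and $V_q$ are known. We take
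$$U_q=V_q+\bar U_q(t,x)+\sum_kg_{q,k}(t,x,\theta_k)R_k,\qquad\langle g_{q,k}\rangle=0 .$$
The added terms lie in the kernel of $\mathcal M$, so the previous equation is not affected. The condition $\langle F_q\rangle=0$ reads
$$\cL\bar U_q=-\sum_j\partial_j\langle Q_{j,q}\rangle ,$$
and we solve it with Lemma \ref{linear}(b).

Next, the products $z_ig_{q,k}$ with $i\neq k$ contain only modes with two nonzero entries. Therefore
$$\ell_kF_q^{(k)}=\frac{G_k}m\big(D_kg_{q,k}+\partial_{\theta_k}(\Theta_kz_kg_{q,k})\big)+F_{q,k}.$$
Here $F_{q,k}=F_{q,k}^{(k)}$ is tame and is determined by $U_1,\dots,U_{q-1}$, $V_q$ and $\bar U_q$. We make this expression vanish with Lemma \ref{linear}(c). Then Lemma \ref{linear}(a) gives $V_{q+1}$. At the last step we put $U_{N+1}=V_{N+1}$.

\emph{The estimates.} All the $U_q$ are tame with absolute exponents. If $P_*$ is large, the sum $\sum\lambda^q|U_q|$ tends to zero with $\mu$, so the Taylor expansion takes place inside $\cB$. The derivatives of $F^{\rm rem}$ in $(x,\theta)$ of order at most $J$ are then bounded by $C$ times an absolute power of $1/\mu$, uniformly in $\lambda$. The negligible terms in (\ref{expansion}) are $O(\lambda^{N+1})$ together with their derivatives.

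After the substitution, each derivative in $x$ costs $\lambda^{-1}$ and an absolute power of $1/\mu$. This gives (\ref{high}) and (\ref{source}) for $P_*$ large enough. It also bounds the left side of (\ref{grad}) by $C\lambda\mu^{-P}\leq C\mu$.

Finally, outside the tubes $U_q$ reduces to its mean, and the means vanish at $t=0$. This gives the statement on the initial support.
\end{proof}

Since $|R_k||\nabla\psi_k|\leq C/m^2$, the bounds (\ref{grad}) and (\ref{burgers}) imply
\begin{equation}\label{lip}
|\nabla(\tilde u-b)|\leq\frac{C\mu}{m^2}.
\end{equation}
The right side is integrable in time, uniformly in $\mu$.

\subsection{Error estimates and growth of the total variation}

We use the local theory of symmetrizable hyperbolic systems \cite{Kato,Majda}. Smooth data with bounded derivatives, taking values in a compact subset of $\mathcal O$, have a unique smooth solution. It continues as long as it stays in such a compact set and its first derivatives stay bounded.

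\begin{lemma}\label{error}
There is an absolute $P\geq\max(P_*,d)$ such that, for $\lambda=\mu^{2P}$ and $\mu$ small, the solution $u$ of (\ref{CL}) with $u(0)=\tilde u(0)$ is smooth on $[0,1]\times\R^d$, takes values in $\cB$, and satisfies
$$\sup_{0\leq t\leq1}\|u(t)-\tilde u(t)\|_{C^2}\leq C\lambda^2 .$$
\end{lemma}

\begin{proof}
We use the variables $(\hat t,\hat x)=\lambda^{-2}(t,x)$. By (\ref{bbounds}), (\ref{lip}) and (\ref{high}), the derivatives of $\tilde u$ in $\hat x$ of orders $1,\dots,J+1$ are bounded by $\lambda^2\Phi(t)$, where
$$\Phi(t)=\frac{C_*}m+\frac{C\mu}{m^2}+C .$$
Indeed, for $|\beta|\geq2$ the bound (\ref{high}) becomes $C\mu^{-P}\lambda^{|\beta|+1}\leq C\lambda^2$. For small $\mu$ we have $\lambda^2\Phi\leq1$.

The difference $e=u-\tilde u$ has bounded support, vanishes at $t=0$, and solves
$$\partial_{\hat t}e+\sum_jA_j(u)\partial_{\hat x_j}e=-\sum_j\big(A_j(u)-A_j(\tilde u)\big)\partial_{\hat x_j}\tilde u-\lambda^2\mathcal F .$$
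Let
$$\mathcal E^2=\sum_{|\beta|\leq J}\int S(u)\partial_{\hat x}^\beta e\cdot\partial_{\hat x}^\beta e\,d\hat x ,$$
and note that $J>d/2+2$. As long as $\mathcal E\leq\lambda^2$, the solution stays in $\cB$. The usual commutator and product estimates in $H^J$ then give
$$\frac{d\mathcal E}{d\hat t}\leq C_*(\lambda^2\Phi+\mathcal E)\mathcal E+C_*\lambda^2\|\mathcal F\|_{H^J(d\hat x)} .$$
By (\ref{source}) and the bound on the support,
$$\|\mathcal F\|_{H^J(d\hat x)}\leq C\mu^{-P}\lambda^{N+1-d}=C\mu^{-P}\lambda^7 .$$
In the original time variable we obtain
$$\frac{d\mathcal E}{dt}\leq C_*(\Phi+1)\mathcal E+C\mu^{-P}\lambda^7 .$$
We have $\exp\big(C_*\int_0^1(\Phi+1)dt\big)\leq C\mu^{-C_*''}$, where $C_*''$ is absolute and independent of $P$. Choose $P=\max(P_*,d,C_*'')$. Then
$$\mathcal E\leq C\mu^{-2P}\lambda^7=C\lambda^6 .$$
For small $\mu$ this is less than $\lambda^2/2$, so the solution continues up to $t=1$. The Sobolev embedding gives $\|e\|_{C^2}\leq C\lambda^{-4}\mathcal E\leq C\lambda^2$ in the variable $x$.
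\end{proof}

From now on $P$ is fixed, and we set
$$\alpha=\frac1{5P}.$$

\begin{lemma}\label{growth}
There is $c_1>0$, independent of $K$, such that for small $\mu$ the solution of Lemma \ref{error} satisfies
$$\int_{\{w\in I',\ x'\in[0,1]^{d-1}\}}|\partial_1u(1,x)|\,dx\geq c_1\sqrt K-\frac1{c_1}.$$
\end{lemma}

\begin{proof}
At $t=1$ we have $m=\mu$, $\partial_1b=-\Gamma'(w)/\mu$, and $r_k=\Gamma'(w)+O(\mu)$. On the region of integration, (\ref{core}), (\ref{grad}) and Lemma \ref{error} give
\begin{equation}\label{Y}
\mu\,\partial_1u=(Y-1)\,\Gamma'(w)+O(\mu),
\end{equation}
where
$$Y=\sum_kY_k,\qquad Y_k(w,\theta_k)=c_0\,p_kG_k\,\partial_\theta Z(c_0\mu\Lambda_k,\theta_k),\qquad\theta_k=\frac{\phi_k(1,w)+s_kx_2}{\lambda\nu_k}.$$

First regard $\theta$ as a free variable in $\T^K$, with $w$ fixed. The $Y_k$ are then independent and have zero mean. By (\ref{Z}) there is $C_1$, independent of $K$ and $\mu$, such that $|Y_k|\leq C_1$ and $\langle Y_k^2\rangle\geq C_1^{-2}$. Hence $\langle Y^2\rangle\geq K/C_1^2$ and $\langle Y^4\rangle\leq4C_1^4K^2$. By H\"older's inequality,
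$$\langle|Y|\rangle\geq\frac{\langle Y^2\rangle^{3/2}}{\langle Y^4\rangle^{1/2}}\geq\frac{\sqrt K}{2C_1^5}.$$

Now substitute the phases, still with $w$ fixed. Their frequencies in $x_2$ are $s_k/(\lambda\nu_k)$. The smallest one is at least $1/(C\rho)$, and each one is at least $1/\rho$ times the previous one. The function $|Y|$ is Lipschitz on $\T^K$, uniformly in $w$ and $\mu$.

Divide $\{0\leq x_2\leq1\}$ into periods of $\theta_K$ and a remainder of length $O(\rho)$. On each period the other phases vary by $O(\rho)$. We may therefore replace $|Y|$ by its average in $\theta_K$, with an error $O(\rho)$. Repeating this for $\theta_{K-1},\dots,\theta_1$ gives
$$\int_0^1|Y|\,dx_2=\langle|Y|\rangle+O(\rho).$$
Since $dx=\mu\,dw\,dx'$, $|I'|=h/3$ and $\Gamma'$ does not vanish, the lemma follows from (\ref{Y}).
\end{proof}

We collect what we have proved in the form in which it will be iterated.

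\begin{proposition}\label{stage}
There is an absolute $L_*$ with the following property. Let $b$ be a background, and let $M>0$ and $\varepsilon\in(0,1)$. For every sufficiently small $\mu$ there is a smooth solution $u=b+\delta$ on $[0,1]\times\R^d$ such that:
\begin{itemize}
\item[(i)] $\delta$ vanishes if $|x|\geq L_*$ or $x_1\geq-2hm$, and $\delta(0)$ is supported in $\{-6h\leq x_1\leq-2h\}$;
\item[(ii)] $\|\delta\|_{L^\infty}\leq\varepsilon$, and $\|\delta(t)\|_{C^{1,\alpha}}\leq\varepsilon$ for $0\leq t\leq1-\varepsilon$;
\item[(iii)] $\TV(u(1);Q)>M$, where $Q=\{|x|<L_*,\ x_1<-2h\mu\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $K$ with $c_1\sqrt K-1/c_1>M$, and let $u$ be given by Lemma \ref{error}. Lemma \ref{growth} gives (iii), provided that $L_*$ is large enough.

The bound on $\|\delta\|_{L^\infty}$ follows from (\ref{grad}) and Lemma \ref{error}. For $t\leq1-\varepsilon$, the bounds (\ref{lip}) and (\ref{high}) and Lemma \ref{error} give
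$$\|\nabla\delta\|_{L^\infty}\leq C\mu\varepsilon^{-2},\qquad\|\nabla^2\delta\|_{L^\infty}\leq C\mu^{-3P}.$$
By interpolation,
$$[\nabla\delta]_\alpha\leq C\varepsilon^{-2}\mu^{1-\alpha-3P\alpha}\leq C\varepsilon^{-2}\mu^{1/5}.$$
This proves (ii) for small $\mu$.

The initial support of $\delta$ is contained in $\supp\chi$. The difference satisfies
$$\partial_t\delta+\sum_jA_j(b)\partial_j\delta=O(|\delta|),$$
with a constant that may depend on $\mu$. Its support therefore spreads at a speed at most $C_*$, and this determines $L_*$.

Finally let $X(t)=-2hm$. On the plane $x_1=X(t)$ we have $b=\Gamma(2h)$. The speed $X'=2h$ of this plane is thus the largest eigenvalue of $A_1(b)$. The boundary term in
$$\frac d{dt}\int_{x_1>X}S(b)\delta\cdot\delta\,dx=\int_{x_1=X}S(b)\big(A_1(b)-X'\big)\delta\cdot\delta\,dx'+O\Big(\int_{x_1>X}|\delta|^2dx\Big)$$
is therefore nonpositive. By Gronwall's inequality, $\delta=0$ for $x_1\geq X(t)$.
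\end{proof}

\begin{remark}\label{density}
By (\ref{Y}), statement (iii) also holds for any single component of $u$ for which the corresponding component of $\Gamma'$ does not vanish. The same is then true in the main theorems. For the Euler equations this applies to the density.
\end{remark}

It remains to rescale. The solutions that we construct on $[0,1]\times\R^d$ satisfy
\begin{equation}\label{normalized}
|u-\bar u|\leq C_*a,\qquad u(0)=\bar u\ \text{ for }|x_1|\geq C_*a,\qquad|\nabla u(0)|\leq C_*,\qquad[\nabla u(0)]_\alpha\leq C_*a^{-\alpha}.
\end{equation}
For $T$ large, take $a=T^{-d}$ and put $u^T(t,x)=u(t/T,x/T)$, which is again a solution. Since $\alpha\leq1/d$,
\begin{equation}\label{scaled}
\|u^T-\bar u\|_{L^\infty}\leq C_*T^{-d},\qquad\|\nabla u^T(0)\|_{L^\infty}\leq C_*T^{-1},\qquad[\nabla u^T(0)]_\alpha\leq C_*T^{-\alpha}.
\end{equation}
Moreover $u^T(0)-\bar u$ is supported in a slab of width $C_*T^{1-d}$, and total variations are multiplied by $T^{d-1}\geq1$. After we undo the change of frame of Section \ref{plane}, the region $\{|x|<L_*T\}$ is contained, for all $t\leq T$, in a fixed ball $B=\{|x|<C_*T\}$.

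\begin{proof}[Proof of Theorem \ref{inflation}]
Choose $T$ so large that (\ref{scaled}) implies (\ref{small}), and let $a=T^{-d}$. By Lemma \ref{planelemma}, the plane waves $v_\zeta$ with $\zeta\equiv\mu$ form a background with $h=a/8$. Apply Proposition \ref{stage} with the given $M$ and with $a$ in place of $\varepsilon$. The resulting solution satisfies (\ref{normalized}), and $u^T$ has the required properties.
\end{proof}

\section{Blow-up and non existence in $BV$}

\subsection{Blow-up of the total variation}

By the rescaling above, Theorem \ref{blowup} follows from the next statement.

\begin{theorem}\label{normalizedblowup}
For every small $a>0$ there is a continuous function $u$ on $[0,1]\times\R^d$ that satisfies (\ref{normalized}), belongs to $C([0,1);C^{1,\alpha})$, and is a classical solution of (\ref{CL}) for $t<1$. Its datum is smooth for $x_1\neq0$. With $B_*=\{|x|<L_*\}$,
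$$\TV(u(1);B_*)=\infty,\qquad\lim_{t\to1^-}\TV(u(t);B_*)=\infty .$$
\end{theorem}

\begin{proof}
We will use the following observation several times. Suppose that $v$ and $v+\delta$ are solutions, and that $v'$ is a solution which agrees with $v$ near the support of $\delta$. Then $v'+\delta$ is a solution, since near each point it equals $v+\delta$ or $v'$.

\emph{The induction.} Let $h_i=8^{-i}a$. Fix a smooth nondecreasing function $\chi_0$ that equals $0$ on $(-\infty,-7]$ and $1$ on $[-6,\infty)$. Start with $\mu_0=1$, $\zeta_0\equiv1$ and $u_0=v_{\zeta_0}$. We construct decreasing numbers $\mu_i\leq e^{-i^2}$, functions
\begin{equation}\label{zeta}
\zeta_i(y)=\zeta_{i-1}(y)-(\mu_{i-1}-\mu_i)\chi_0(y/h_i),
\end{equation}
and smooth solutions on $[0,1]\times\R^d$ of the form
$$u_i=v_{\zeta_i}+\delta_1+\dots+\delta_i .$$
Each $\delta_i$ will satisfy $\|\delta_i\|_{L^\infty}\leq2^{-i}a$ and will be supported in
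$$\mathcal S_i=\{x_1\leq-2h_i(1+\mu_i-t)\}.$$

The function $\zeta_i$ is nonincreasing and equals $\mu_i$ on $[-6h_i,\infty)$. So $\mathcal S_i$ is the set of points whose label for $v_{\zeta_i}$ is at most $-2h_i(1+\mu_i)$. All later steps modify $\zeta$ only for $y\geq-7h_i/8$. They therefore do not change the plane wave in a neighbourhood of $\mathcal S_i$.

Suppose that $u_{i-1}$ has been constructed. For $\mu<\mu_{i-1}$ define $\zeta^\mu$ by (\ref{zeta}), with $\mu$ in place of $\mu_i$, and put
$$b^\mu=v_{\zeta^\mu}+\delta_1+\dots+\delta_{i-1}.$$
By the observation above, $b^\mu$ is a smooth solution. The functions $\delta_1,\dots,\delta_{i-1}$ do not depend on $\mu$, and they are supported at labels $y\leq-16h_i$. By Lemma \ref{planelemma}, $b^\mu$ is a background with $h=h_i$. The earlier steps affect only the constants $C$ and $C_\beta$ in (\ref{bbounds}).

We apply Proposition \ref{stage} with $M=i$ and with a number $\varepsilon_i$ specified below. This gives $\mu_i$, which we may take smaller than $e^{-i^2}$, the function $\delta_i$, and an open set $Q_i\subset B_*$ with $\{1\}\times Q_i\subset\mathcal S_i$ and $\TV(u_i(1);Q_i)>i$.

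By lower semicontinuity there is $d_i>0$ such that every continuous function within $d_i$ of $u_i(1)$, uniformly on $Q_i$, has total variation greater than $i$ on $Q_i$. The number used at step $i$ is
$$\varepsilon_i=2^{-i}\min(a,d_1,\dots,d_{i-1}).$$

\emph{The limiting plane wave.} Since $\mu_i\leq e^{-i^2}$, the functions $\zeta_i$ converge in every $C^k$ to a nonincreasing function $\zeta_\infty$. It is positive for $y<0$ and zero for $y\geq0$. The function $y\mapsto\zeta_\infty(ay)$ is bounded in $C^2$ by an absolute constant.

By (\ref{slope}), the corresponding profile satisfies $W'(y)>-1$ for all $y\neq0$. Hence $y\mapsto y+tW(y)$ is a homeomorphism of $\R$ for every $t\in[0,1]$, and its inverse is continuous in $(t,x_1)$. So $v_{\zeta_\infty}$ is continuous on $[0,1]\times\R^d$. It is a smooth solution for $t<1$, it satisfies (\ref{normalized}), and it agrees with $v_{\zeta_i}$ near $\mathcal S_i$.

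\emph{The solution.} Define
$$u=v_{\zeta_\infty}+\sum_{i\geq1}\delta_i .$$
By the observation at the start of the proof, the partial sums are smooth solutions for $t<1$. By Proposition \ref{stage}(ii), the series converges uniformly on $[0,1]\times\R^d$, and in $C([0,t_0];C^{1,\alpha})$ for every $t_0<1$. The equation then gives the convergence of the time derivatives. Thus $u$ is continuous up to $t=1$ and is a classical solution for $t<1$.

We have $\sum_i\|\delta_i(0)\|_{C^{1,\alpha}}\leq a$ and $\sum_i\|\delta_i\|_{L^\infty}\leq a$, and $\delta_i(0)$ is supported in $\{-6h_i\leq x_1\leq-2h_i\}$. So $u$ satisfies (\ref{normalized}), and $u(0)$ is smooth for $x_1\neq0$.

On $Q_i$ we have
$$|u(1)-u_i(1)|\leq\sum_{i'>i}\varepsilon_{i'}<d_i .$$
Therefore $\TV(u(1);B_*)>i$ for every $i$. Finally $u(t)\to u(1)$ uniformly on $B_*$ as $t\to1^-$. By lower semicontinuity, $\TV(u(t);B_*)\to\infty$.
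\end{proof}

\subsection{Non existence in $BV$}

\begin{proof}[Proof of Theorem \ref{nonexistence}]
Let $u^T$ be the rescaling of the solution of Theorem \ref{normalizedblowup}, with $a=T^{-d}$, written in the original frame. Its total variation blows up on the ball $B=\{|x|<C_*T\}$. For large $T$ it takes values in $\mathcal K$.

Put $L=C_*+c_{\mathcal K}$, with $c_{\mathcal K}$ as in Section \ref{entropy}. Choose $\chi_1\in C_c^\infty(\R^d)$ with $0\leq\chi_1\leq1$ and $\chi_1=1$ for $|x|\leq L$, and define
$$u_0=\bar u+\chi_1(x/T)\big(u^T(0,x)-\bar u\big).$$
By (\ref{scaled}), $\|u_0-\bar u\|_{C^{1,\alpha}}\to0$ as $T\to\infty$. The support of $u_0-\bar u$ lies in a slab of width $C_*T^{1-d}$ and in a ball of radius $CT$, where $C$ does not depend on $T$. Its measure is therefore bounded independently of $T$. Hence $\|u_0-\bar u\|_{W^{1,1}}\to0$ as well. Fix $T$ so large that the sum of the two norms is at most $\varepsilon$.

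Let $u$ be an entropy solution with datum $u_0$ and values in $\mathcal K$. For every $t_0<T$, the function $u^T$ is Lipschitz on $[0,t_0]\times\R^d$. By weak-strong uniqueness, $u=u^T$ almost everywhere in $(0,T)\times B$. Since $\TV(u^T(t);B)\to\infty$ as $t\to T^-$, we conclude that $u\notin L^\infty(0,T;BV(B))$.
\end{proof}

\end{document}
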